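\documentclass[twoside]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{table}{section}
\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Q{{\mathbb Q}}
\newcommand\bL{{\mathbb L}}
\newcommand\cS{{\mathcal S}}
\newcommand\ocS{\overline{\mathcal S}}
\newcommand\Res{\operatorname{Res}}
\newcommand\md{\operatorname{mod}}
\newcommand\df[1]{\textbf{\textit{#1}}}
\newcommand\nr[1]{\langle #1\rangle}
\newtheorem{lem}[table]{Lemma}
\newtheorem{theo}[table]{Theorem}
\newtheorem{coro}[table]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[table]{\indent Definition}
\newtheorem{rem}[table]{\indent Remark}

\begin{document}

\title{\bf The Gonality of the Periodic Curves\\ of Cubic Polynomial Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\cS_p$ be the curve of monic centered cubic polynomials whose marked
critical point has period $p$, and let $d_p\sim 3^{p-1}$ be its degree.
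The Euler characteristic formula of Bonifant, Kiwi and Milnor shows that the
genus of $\cS_p$ is exponentially large. We prove that the same is true of the
gonality, and determine it within a factor of three: for every $p\ge 3$, the
least degree of a non-constant rational function on $\cS_p$ lies between
$d_p/9$ and $d_p/3$. We also prove their conjecture that the canonical
parameter is not single valued on $\cS_p$ when $p\ge 3$.
\end{abstract}

\noindent
{\bf Keywords:} cubic polynomials, gonality, Euler characteristic,
Puiseux series, canonical parameter.

\vspace{.2cm}
\noindent
{\bf Mathematics Subject Classification (2020):} 37F10, 37P45, 14H51.

\section{Introduction}

For $(a,v)\in\C^2$, the polynomial
$$ F(z)~=~z^3-3a^2z+2a^3+v $$
has a critical point at $a$, with critical value $v$. Milnor's curve $\cS_p$
is the set of parameters for which $a$ has exact period $p$ (see \cite{M}).
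Its degree $d_p$ is determined by $\sum_{j|p}d_j=3^{p-1}$. Adding one
\df{ideal point} at each of its $N_p\le d_p$ ends gives a compact Riemann
surface $\ocS_p$, which is connected by a theorem of Arfeux and Kiwi \cite{AK}.
Bonifant, Kiwi and Milnor \cite{BKM} proved that
$\chi(\cS_p)=(2-p)\,d_p$, so that the genus of $\ocS_p$ is
\begin{equation}\label{e-genus}
 g_p~=~1+\tfrac12\big((p-2)\,d_p-N_p\big)~\sim~\tfrac12\,p\,d_p\,.
\end{equation}
The \df{gonality} $\gamma_p$ is the least degree of a non-constant
meromorphic function on $\ocS_p$. Large gonality forces large genus, but
hyperelliptic curves show that the converse is false. We will strengthen the
growth of the genus by proving that
$$ d_p/9~\le~\gamma_p~\le~d_p/3\qquad\text{for every }p\ge3\,. $$

Section~\ref{s-gon} states this theorem with its consequences, compares it
with earlier work, and proves the upper bound. Section~\ref{s-res} bounds the
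degree of an arbitrary function from below by an integral over the tree spanned
by the Puiseux series of the curve. Section~\ref{s-balls} describes the outer
part of this tree, and Section~\ref{s-eul} uses the Euler characteristic to
control its inner part. The lower bound is deduced in Section~\ref{s-low}.
Section~\ref{s-can} settles the conjecture of \cite[Remark~2.1]{BKM} on the
canonical parameter.

\section{The Gonality of $\cS_p$}\label{s-gon}

We move the marked critical point to the origin. With $\alpha=3a$ and
$c=v-a$, the map $F$ becomes $f(z)=z^2(z+\alpha)+c$. The points
$z_j=f^{\circ j}(0)=F^{\circ j}(a)-a$ of the critical orbit satisfy
\begin{equation}\label{e-rec}
 z_1~=~c\,,\qquad z_{j+1}~=~z_j^2\,(z_j+\alpha)+c\,.
\end{equation}
Thus $z_j$ is a polynomial in $\alpha$ and $c$, monic of degree $3^{j-1}$ in
$c$. We will use three known results, valid for all $p\ge1$.

\begin{itemize}
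\item[{\bf(A)}] $\cS_p$ is a smooth affine curve, along which the gradient of
$z_p$ never vanishes \cite[Theorem~5.2]{M}.
\item[{\bf(B)}] $\cS_p$ is connected \cite{AK}.
\item[{\bf(C)}] $\chi(\cS_p)=(2-p)\,d_p$ \cite[Theorem~7.2]{BKM}.
\end{itemize}

\noindent Since $z_{kj}\equiv z_j$ modulo $z_j^2$, it follows from (A) that
$z_p$ has no repeated factor. Hence
$$ z_p~=~\prod_{j|p}\Psi_j\,,\qquad \Psi_p~=~\prod_{j|p}z_j^{\;\mu(p/j)}\,,$$
where $\mu$ is the M\"obius function, and where $\Psi_j$ is the irreducible
equation of $\cS_j$, monic of degree $d_j$ in $c$.

\begin{theo}\label{t-main}
For $p\ge3$, every non-constant meromorphic function on $\ocS_p$ has degree at
least $d_p/9$, and there is one of degree $\lfloor d_p/3\rfloor$.
\end{theo}

Table~\ref{ta-1} shows the first cases. The genera come from the computations
of DeMarco and Schiff \cite{DS}.

\begin{table}[ht]
\begin{center}
\begin{tabular}{lcccccc}
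$p$ & 3&4&5&6&7&8\\[.5ex]
$d_p$ & 8&24&80&232&728&2160\\
$g_p$ & 1&15&93&393&1619&5925\\
$\gamma_p\ge$ & 1&3&9&26&81&240\\
$\gamma_p\le$ & 2&8&26&77&242&720
\end{tabular}
\end{center}
\vspace{-.3cm}
\caption{\textsl{Degree, genus, and the bounds of Theorem~\ref{t-main}.}\label{ta-1}}
\end{table}

The theorem can be restated as an extension of the genus formula
(\ref{e-genus}), which is the case $Z=0$ of the following.

\begin{coro}\label{c-forms}
Let $p\ge3$, and let $Z$ be an effective divisor on $\ocS_p$ with
$\deg Z<d_p/9$. Then the space of holomorphic $1$-forms vanishing on $Z$ has
dimension exactly
$$ 1+\tfrac12\big((p-2)\,d_p-N_p\big)-\deg Z\,. $$
This formula fails for some $Z$ of degree $\lfloor d_p/3\rfloor$.
\end{coro}

{\bf Proof.} By Riemann--Roch, the dimension is $g_p-\deg Z$ if and only if
every function with poles bounded by $Z$ is constant.\qed

\begin{coro}\label{c-arith}
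Let $p\ge 3$, and let $K$ be a number field. Only finitely many points of
$\cS_p$ have degree less than $d_p/18$ over $K$, while infinitely many have
degree at most $d_p/3$.
\end{coro}

{\bf Proof.} By Frey \cite{F}, a geometrically irreducible curve with
infinitely many points of degree at most $r$ over a number field has gonality at
most $2r$. For the second assertion, take the preimages of rational numbers
under the functions of Lemma~\ref{l-upper} below, which are defined over
$\Q$.\qed

\begin{rem}
For modular curves, a lower bound for the gonality which is linear in the degree
is due to Abramovich \cite{A}. In dynamics, gonality has been studied for
dynatomic curves, which mark a periodic point in a fixed one-parameter family.
Doyle and Poonen \cite{DP} gave a lower bound linear in the period for the
unicritical family, and Ji and Xie \cite{JX} showed that the gonality tends to
infinity for every non-isotrivial family. The curves $\cS_p$ are not of this
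kind. The Castelnuovo--Severi argument of \cite{DP} divides the genus by the
degree of a known function, so that with (\ref{e-genus}) and the function $a$
it can only give a bound of order $p$. We know of no earlier exponential lower
bound for $\gamma_p$.
\end{rem}

The upper bound in Theorem~\ref{t-main} comes from two explicit functions.

\begin{lem}\label{l-upper}
For $p\ge 3$, the functions $c$ and $y=z_2/c=c^2+\alpha c+1$ on $\ocS_p$ have
degrees $\big(d_p-\mu(p)\big)/3$ and $\big(d_p+2\mu(p)\big)/3$. The smaller of
these two integers is $\lfloor d_p/3\rfloor$.
\end{lem}

{\bf Proof.} The degree of $z_j$ in $\alpha$ is $0$ for $j=1$, and is
$3^{j-2}$ for $j\ge2$. M\"obius inversion gives the degree of $\Psi_p$ in
$\alpha$, which is the degree of the function $c$.

Where $c\ne0$ we can use $(c,y)$ as coordinates. The quotients $w_j=z_j/c$
satisfy
$$ w_2~=~y\,,\qquad w_{j+1}~=~c^2w_j^2(w_j-1)+(y-1)\,w_j^2+1\,. $$
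So for $j\ge2$, $w_j$ is a polynomial in $(c,y)$ of degree $3^{j-2}-1$ in $c$.
It is not divisible by $c$, since it equals $1$ when $y=1$, and hence it has no
repeated factor. Therefore the degrees of $y$ on the curves $\cS_i$ with $i|j$
and $i\ge3$ add up to $3^{j-2}-1$ for $j\ge2$, and to $0$ for $j=1$. Now apply
M\"obius inversion again.\qed

\begin{rem}
We have not determined the exact value of $\gamma_p$. The natural guess is
$\gamma_p=\lfloor d_p/3\rfloor$, which is correct for $p=3$.
\end{rem}

\section{Puiseux Series and Resultants}\label{s-res}

(Compare \cite[\S2]{K}.) Let $\bL$ be the completion of the field of Puiseux
series in $1/\alpha$ with complex coefficients, normed so that
$\log|R|=\deg R$ for every non-zero $R\in\C[\alpha]$. This field is
algebraically closed and ultrametric. A \df{ball} of \df{size} $s=s(B)\in\R$ is
a set
$$ B~=~\{z\in\bL~;~\log|z-b|\le s\}\,. $$
Every point of $B$ is a center, and any two balls are nested or disjoint. For
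a polynomial $g(z)=\sum g_i(z-b)^i$, the supremum of $|g|$ on $B$ is
$|g|_B=\max_i|g_i|\,e^{is}$. The following standard facts come from the Newton
polygon.

\begin{itemize}
\item[{\bf(N1)}] The number of roots of $g\ne0$ in $B$ is the largest $i$ for
which this maximum is attained. Hence it is the right hand slope of $\log|g|_B$
as a function of $s$, and it does not change if we add to $g$ a polynomial of
smaller supremum on $B$.
\item[{\bf(N2)}] A non-constant $g$ maps $B$ onto the ball of radius
$|g-g(b)|_B$ about $g(b)$, multiplying distances by at most the ratio of the two
radii. Every value is taken the same number $\deg(g|B)$ of times, and $B$
contains $\deg(g|B)-1$ critical points, counted with multiplicity.
\end{itemize}

Let $D=\{z\,;\,|z|\le|\alpha|\}$, a ball of size $1$. We regard each $z_j$ as a
polynomial in $c$ over $\bL$. Equation (\ref{e-rec}) shows that once $z_j(c)$
lies outside of $D$, all later points of the orbit do also. Hence the sets
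$$ M_k~=~\{c\in\bL~;~z_k(c)\in D\} $$
satisfy $D=M_1\supset M_2\supset\cdots$, and each of them contains the roots of
every $z_j$. These roots are simple.

\begin{definition}
Fix $p\ge3$, and write $d=d_p$. The \df{tree} $T$ is the set of all balls
$B\subset D$ which contain a root of $z_p$. Let $\widehat n(B)$ be the number
of roots of $z_p$ in $B$, and let $n(B)$ be the number of roots of $\Psi_p$ in
$B$. Functions on $T$ are integrated with respect to size:
$$ \int_T\varphi~=~\int_{-\infty}^1\Big(\sum_{B\in T,~s(B)=s}\varphi(B)\Big)\,ds\,. $$
\end{definition}

Suppose that $g\in\C[\alpha,c]$ does not vanish identically on $\cS_p$, and let
$\rho_g(B)$ be its number of roots in $B$. Since $\Psi_p$ is monic, the number
of zeros of $g$ on the affine curve $\cS_p$ is the degree of the resultant
$\Res_c(\Psi_p,g)\in\C[\alpha]$. Thus (N1) gives
\begin{equation}\label{e-zeros}
 \#\{\text{zeros of $g$ on }\cS_p\}~=\sum_{\Psi_p(b)=0}\log|g(b)|
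 ~=~d\,\log|g|_D-\int_T n\,\rho_g\,.
\end{equation}

Let $\nr{s}$ denote the distance from $s\in\R$ to the nearest integer.

\begin{theo}\label{t-tree}
If a non-constant meromorphic function $\phi$ on $\ocS_p$ has degree
$\gamma<d$, then there is an integer $1\le m\le d/2$ such that, with $x=m/d$,
\begin{equation}\label{e-tree}
 2x\gamma~\ge~x^2d^2-\int_T\big(x^2n^2-\nr{xn}^2\big)\,.
\end{equation}
\end{theo}

The integrand vanishes where $n\le1$, so the integral is finite.\medskip

{\bf Proof.} The function field of $\cS_p$ has degree $d$ over $\C(\alpha)$.
Hence the elements $c^i$ and $\phi\,c^i$ with $0\le i\le d/2$ are linearly
dependent over $\C(\alpha)$. A non-zero polynomial of degree less than $d$ in
$c$ cannot vanish identically on $\cS_p$. So we can write $\phi=U_0/V_0$, with
$U_0$ and $V_0$ coprime in $\C[\alpha,c]$, the larger of their degrees in $c$
being some $m\le d/2$. Here $m\ge1$, since a non-constant function of $\alpha$
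has degree at least $d$ on $\ocS_p$.

Put $U=U_0-\lambda V_0$ and $V=U_0-\lambda'V_0$, with $\lambda\ne\lambda'$ in
$\C$. For given $u,w\in\bL$ we have $|u-\lambda w|=\max(|u|,|w|)$ for all but
finitely many $\lambda$. Apply this to the Taylor coefficients of $U_0$ and
$V_0$ at each root of $z_p$. For generic $\lambda$ and $\lambda'$, it follows
that $U$ and $V$ both have degree $m$ in $c$, that
$\log|U|_D=\log|V|_D=:H$, and that $\rho_U=\rho_V=:\rho$ on $T$. We may also
assume that all $\gamma$ zeros of $U/V=(\phi-\lambda)/(\phi-\lambda')$ lie on
the affine curve.

The number of zeros of $U$ on $\cS_p$ is then
$\gamma+\sum\min({\rm ord}\,U,\,{\rm ord}\,V)$, summed over the points of
$\cS_p$. Since the curve is smooth, this last sum equals
$$ \dim\C[\alpha,c]/(\Psi_p,U,V)~\le~\dim\C[\alpha,c]/(U,V)~\le~R\,,$$
where $R\ge0$ is the degree of the non-zero polynomial $\Res_c(U,V)$. Using
(\ref{e-zeros}) and $2x\le1$, we obtain
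\begin{equation}\label{e-noether}
 \gamma~\ge~dH-\int_Tn\rho~-R~\ge~dH-\int_Tn\rho~-\frac{R}{2x}\,.
\end{equation}

To estimate $R$, write $u^*=\max(1,\log|u|)$ for $u\in\bL$. If $u$ is a root of
$U$ and $w$ is a root of $V$, then
$$ \log|u-w|~\le~u^*+w^*-1-\int_T{\bf 1}_{\{u,\,w\,\in\,B\}}\,. $$
Indeed, if both lie in $D$, then the balls of $T$ containing both have distinct
sizes between $\log|u-w|$ and $1$. Otherwise the integral is zero, and we use
the ultrametric inequality. Now $H$ is the degree of the leading coefficient of
$U$ plus the sum of the $u^*$, and similarly for $V$. Summing over all $m^2$
pairs $(u,w)$ therefore gives
$$ R~\le~2mH-m^2-\int_T\rho^2\,. $$
When this is substituted in (\ref{e-noether}), the terms in $H$ cancel, leaving
$$ 2x\gamma~\ge~m^2-\int_T\big(x^2n^2-(xn-\rho)^2\big)\,. $$
Since $\rho$ takes integer values, $|xn-\rho|\ge\nr{xn}$.\qed

\begin{rem}
The first inequality in (\ref{e-noether}) is the kind of estimate which
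underlies Max Noether's theorem on the gonality of plane curves, and its
extensions by vector bundle methods. (Compare Lazarsfeld \cite{L}.) Expressing
resultants as energy integrals over a tree is also a familiar device. (Compare
Favre and Rivera-Letelier \cite{FRL}.) In our case the term $\nr{xn}^2$, which
comes from integrality, supplies most of the final bound.
\end{rem}

\section{Parameter Balls}\label{s-balls}

For any non-constant polynomial $g$, the set $g^{-1}(D)$ is a finite disjoint
union of balls which map onto $D$, with degrees adding up to $\deg g$. These are
the maximal balls in $g^{-1}(D)$.

\begin{definition}
The maximal balls of $M_k=z_k^{-1}(D)$ are the \df{parameter balls of level
$k$}. Such a ball has \df{degree} $\delta(B)=\deg(z_k|B)$, and is \df{simple}
if $\delta(B)=1$. For a fixed parameter in $D$, the maximal balls of
$f^{-\ell}(D)$ are the \df{puzzle pieces of level $\ell$}, and $P_\ell(z)$
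denotes the one which contains $z$.
\end{definition}

The next lemma belongs to Kiwi's non-archimedean version \cite{K} of the
Branner--Hubbard theory \cite{BH}. We include a proof. Its second step follows
the comparison of moduli in \cite[\S5]{BKM}.

\begin{lem}\label{l-phase}
Let $B$ be a parameter ball of level $k$, let $f$ be the map with parameter
$b\in B$, and put $\zeta_j=z_j(b)$.
\begin{itemize}
\item[{\bf(a)}] For $1\le j\le k$ we have $z_j(B)=P_{k-j}(\zeta_j)$ and
$\deg(z_j|B)=\deg(f^{\circ(j-1)}|B)$.
\item[{\bf(b)}] If $k\ge2$, the parameter ball $B'\supset B$ of level $k-1$
has size $s(B)+2/\delta(B)$. A ball $E$ with $B\subset E\subsetneq B'$ meets
$M_k$ only in $B$.
\end{itemize}
\end{lem}

{\bf Proof. Step 1.} Let $P$ be a puzzle piece of level $\ell$, with
$1\le\ell<k$, and let $P'\supset P$ be the piece of level $\ell-1$. Then
$f^{\circ\ell}(P')=f(D)$ is the ball of size $3$ about zero. The critical values
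of $f^{\circ\ell}$ are $\zeta_1,\ldots,\zeta_\ell\in D$, together with forward
images of $-2\alpha/3$, which have norm at least $|\alpha|^3$. So if
$P\subset E\subsetneq P'$, then all critical points of $f^{\circ\ell}$ in the
ball $E$ lie in pieces of level $\ell$. If the pieces in $E$ have degrees
$\delta_i$, then (N2) gives $(\sum\delta_i)-1=\sum(\delta_i-1)$. Thus $P$ is the
only such piece, and (N1) yields
$$ \md(P)~:=~s(P')-s(P)~=~2/\deg(f^{\circ\ell}|P)\,. $$
Note that $\deg(f|P)$ is $2$ if $0\in P$, and is $1$ otherwise. In particular
$\md(P)=\md\big(f(P)\big)$ whenever $0\notin P$ and $\ell\ge2$.
\smallskip

{\bf Step 2.} Let $B_j=P_{k-j}(\zeta_j)$, so that $f(B_j)=B_{j+1}$ and
$$ s(B_j)~=~1-\sum_{\ell=1}^{k-j}\md P_\ell(\zeta_j)\,. $$
We claim that $s(B_j)>s(B_1)$ for $2\le j\le k$. For $1\le \ell\le k-j$, let
$\tau(\ell)\le j-1$ be the least $\tau\ge0$ with
$b\in P_{\ell+\tau}(\zeta_{j-\tau})$. This is a non-decreasing function of
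$\ell$, so that $\ell\mapsto\ell+\tau(\ell)$ is injective. For
$1\le\tau\le\tau(\ell)$ the piece $P_{\ell+\tau}(\zeta_{j-\tau})$ does not
contain $0$, since its image does not contain $b$. Hence
$\md P_\ell(\zeta_j)=\md P_{\ell+\tau(\ell)}(b)$. The sum for $B_j$ therefore
consists of only $k-j$ of the $k-1$ terms in the sum for $B_1$, which proves
the claim.
\smallskip

{\bf Step 3.} Let $r_j$ be the radius of $B_j$. We have
$z_{j+1}(c)=f\big(z_j(c)\big)+(c-b)$, and $r_1<r_{j+1}$. By (N2) and induction,
it follows that
$$ \big|z_j-f^{\circ(j-1)}\big|_{B_1}~<~r_j\qquad\text{for }1\le j\le k\,. $$
Thus $z_j$ and $f^{\circ(j-1)}$ have the same image $B_j$ and the same degree on
$B_1$. Taking $j=k$, we see that $B_1=B$, which proves (a).

In the same way $B'=P_{k-2}(b)$, so Step~1 gives $s(B')-s(B)=2/\delta(B)$.
Between $B$ and $B'$ the function $\log|z_k|_E$ starts at $1$, has slope at
least $\delta(B)$, and stays at most $3$ by (\ref{e-rec}). Its slope must
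therefore be exactly $\delta(B)$. So $E$ contains no root of $z_k$ outside of
$B$, which proves (b).\qed

\begin{lem}\label{l-count}
Let $B$ be a parameter ball of level $k$.
\begin{itemize}
\item[{\bf(a)}] For $j\ge k$, the polynomial $z_j$ has $3^{j-k}\delta(B)$ roots
in $B$.
\item[{\bf(b)}] The product $z_1\cdots z_{k-1}$ has $\delta(B)-1$ roots in $B$,
counted with multiplicity.
\end{itemize}
The number of parameter balls of level $k$ is $(3^{k-1}+1)/2$.
\end{lem}

{\bf Proof.} Both $z_k$ and $z_k+\alpha$ have $\delta(B)$ roots in $B$, and
have supremum $|\alpha|$ there. So (a) follows inductively from (\ref{e-rec})
and (N1). By Lemma~\ref{l-phase}, for $j<k$ the degree $\deg(z_{j+1}|B)$ is
twice $\deg(z_j|B)$ if $0\in z_j(B)$, and is equal to it otherwise. In both
cases the increase is the number of roots of $z_j$ in $B$, which proves (b).
Summing (b) over all $B$ shows that the number of balls is
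$3^{k-1}-\sum_{j<k}3^{j-1}$.\qed

\begin{lem}\label{l-simple}
Let $u_k=3^{k-1}\theta_k$ be the number of simple balls of level $k$. Then
\begin{equation}\label{e-cal}
 \theta_k~=~1-2\sum_{1\le j\le k/2}3^{-j}\,\theta_j\,.
\end{equation}
In particular $u_1,\ldots,u_6$ are $1,1,3,7,21,57$, the sequence $\theta_k$ is
non-increasing, and $\theta_k\ge\frac29\cdot\frac{82}{81}$ for all $k$.
\end{lem}

(The same sequence was found by Calegari \cite{C}, who counted the short
components of the tautological lamination in degree three.)\medskip

{\bf Proof.} If a ball $B$ of level $k$ is not simple, let $i<k$ be the last
index with $0\in z_i(B)$. By the preceding proof, $\delta(B)$ is twice the
number of roots of $z_i$ in $B$. Hence $3^{k-1}-u_k$ is twice the number of
pairs $(i,b)$, with $1\le i<k$ and $z_i(b)=0$, such that the level $k$ ball $B$
around $b$ satisfies
$$ 0\notin z_{i+\tau}(B)\qquad\text{for}\quad 1\le\tau<j:=k-i\,. $$
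Let $B^*$ be the level $j$ ball around $b$. Since
$\zeta_{i+\tau}=\zeta_\tau$, Lemma~\ref{l-phase} gives
$z_{i+\tau}(B)=P_{j-\tau}(\zeta_\tau)=z_\tau(B^*)$. So the condition says
precisely that $B^*$ is simple. By Lemma~\ref{l-count}, a simple ball of level
$j$ contains $3^{i-j}$ roots of $z_i$ if $i\ge j$, and none otherwise. Thus
$3^{k-1}-u_k=2\sum_{j\le k/2}3^{k-2j}u_j$, which is (\ref{e-cal}). Finally,
since $\theta_j\le 7/27$ for $j\ge4$, we have
$$ \theta_k~\ge~\frac{19}{81}-\frac{14}{27}\sum_{j\ge4}3^{-j}~=~\frac{164}{729}
 ~=~\frac29\cdot\frac{82}{81}\,.\eqno\square $$

\section{The Euler Characteristic and the Inner Tree}\label{s-eul}

The \df{outer tree} $T^+\subset T$ consists of those balls which contain a
parameter ball of level $p$. Its complement $T^-$ is the \df{inner tree}. By
Lemmas~\ref{l-phase} and \ref{l-count}, the outer tree has one \df{edge} for
each parameter ball $B$ of level $k$ with $2\le k\le p$, leading from $B$ to
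the ball of level $k-1$ around it. This edge has length $2/\delta(B)$. The
functions $n$ and $\widehat n$ are constant along it, with
$\widehat n=3^{p-k}\delta(B)$. Hence the integral of $\widehat n$ over the edge
is $2\cdot3^{p-k}$. Adding these up, we find that
\begin{equation}\label{e-outer}
 \int_{T^+}n\,\widehat n~=~d\,(3^{p-1}-1)\,,\qquad
 \int_{T^+}\widehat n~=~(p-1)\,3^{p-1}+\frac{3^{p-1}-1}2\,.
\end{equation}
We do not need to describe the inner tree, since (C) bounds its total
branching.

\begin{lem}\label{l-inner}
With $j$ ranging over the proper divisors of $p$,
$$ \int_{T^-}n\,(\widehat n-1)~\le~\frac{d-1}2+\sum_j\Big(p-\frac{3j}2\Big)d_j\,. $$
\end{lem}

{\bf Proof.} Write $z_j'=\partial z_j/\partial c$. By (A), the zeros of $z'_j$
on $\cS_j$ are the critical points of the proper map $\alpha:\cS_j\to\C$, with
the same multiplicities. By (C) and the Riemann--Hurwitz formula, there are
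$(j-1)\,d_j$ of them. In other words,
\begin{equation}\label{e-disc}
 \sum_{\Psi_j(b)=0}\log|z_j'(b)|~=~(j-1)\,d_j\qquad\text{for every }j\ge1\,.
\end{equation}
Now $z'_p(b)$ is the product of the differences between $b$ and the other roots
of $z_p$. So for $j=p$ the left side is $d\,(3^{p-1}-1)-\int_Tn(\widehat n-1)$.
Comparing with (\ref{e-outer}), we get
\begin{equation}\label{e-A}
 \int_{T^-}n\,(\widehat n-1)~=~\int_{T^+}\widehat n~-\int_{T^+}(\widehat n-n)~-~(p-1)\,d\,.
\end{equation}

The integral of $\widehat n-n$ is the sum of $1-s_b$ over the roots $b$ of the
$\Psi_j$ with $j$ a proper divisor of $p$, where $s_b$ is the size of the level
$p$ ball around $b$. Since $2j\le p$, we have $|z_{2j}-z_j|\le|\alpha|$ on this
ball. The Taylor series of $z_{2j}-z_j=f^{\circ j}(z_j)-f^{\circ j}(0)$ at $b$
begins with the term
$$ \alpha\,\prod_{i=1}^{j-1}f'\big(z_i(b)\big)\cdot z_j'(b)^2\,(c-b)^2\,. $$
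Each point $z$ of the periodic orbit satisfies $|z^2(z+\alpha)|\le|\alpha|$.
Hence $|z|<|\alpha|$ or $|z+\alpha|<|\alpha|$, and so
$|f'(z)|=|z\,(3z+2\alpha)|=|\alpha z|$. It follows that
$$ -s_b~\ge~\log|z_j'(b)|+\frac12\sum_{i=1}^{j-1}\big(1+\log|z_i(b)|\big)\,. $$
Sum this over the roots of $\Psi_j$. The terms $\log|z_i(b)|$ add up to zero,
since $z_i$ has no zeros on $\cS_j$. Using (\ref{e-disc}), we obtain
$\sum_b(1-s_b)\ge\frac12(3j-1)\,d_j$. The lemma now follows from
(\ref{e-outer}), (\ref{e-A}) and the identity $3^{p-1}=d+\sum_jd_j$.\qed
\medskip

One segment of the inner tree can be seen directly. Let $G_1(\beta)=\beta$ and
$G_{j+1}=G_j^2+\beta$ be the critical orbit of the quadratic map $z^2+\beta$,
and let
$$ q_p~=~\sum_{j|p}\mu(p/j)\,2^{j-1} $$
be the number of roots of $G_p$ of exact period $p$.

\begin{lem}\label{l-quad}
The inner tree contains a segment $\Gamma$ of length $2^{2-p}$ on which
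$\widehat n=2^{p-1}$ and $n=q_p$.
\end{lem}

{\bf Proof.} In terms of $\beta=\alpha c$ and $Z_j=\alpha z_j$, Equation
(\ref{e-rec}) reads
\begin{equation}\label{e-quad}
 Z_1~=~\beta\,,\qquad Z_{j+1}~=~Z_j^2+\beta+Z_j^3/\alpha^2\,.
\end{equation}
Consider the ball $E$ defined by $\log|\beta|\le\sigma$, where
$0\le\sigma<2^{2-p}$. We have $\log|G_j|_E=2^{j-1}\sigma$, which is less than
$1$ for $j<p$. Hence by induction $|Z_j-G_j|_E<|G_j|_E$ for all $j\le p$. Thus
$z_j$ has $2^{j-1}$ roots in $E$, and $\log|z_p|_E=2^{p-1}\sigma-1<1$. These
balls form the required segment.\qed
\medskip

Define
$$ \epsilon_p~=~\frac32-\frac23\,q_p+\sum_{j|p,\;j<p}\Big(p-\frac{3j}2\Big)d_j\,,
\qquad \kappa(x)~=~\max\Big(\frac32\,x^2,~2x-\frac12\Big)\,. $$
Note that $\kappa=\frac32x^2$ for $0<x\le\frac13$, while $\kappa=2x-\frac12$
for $\frac13\le x\le\frac12$.

\begin{coro}\label{c-inner}
For $0<x\le 1/2$,
$$ \int_{T^-}\big(x^2n\,\widehat n-\nr{xn}^2\big)~\le~\kappa(x)\,\Big(\frac d2+\epsilon_p\Big)\,. $$
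Furthermore $\epsilon_4=2$ and $\epsilon_6=6$, while $\epsilon_p<0$ for $p=5$
and for all $p\ge7$.
\end{coro}

{\bf Proof.} The integrand is everywhere at most $\kappa\,n(\widehat n-1)$. For
$\widehat n\ge3$ this holds because $\widehat n\le\frac32(\widehat n-1)$. For
$n\le1$ the integrand is $x^2n(\widehat n-1)$, and for $n=\widehat n=2$ it is
$\max(0,4x-1)$.

On $\Gamma$ we use instead the bound $x^2n\widehat n$, whose integral is
$2q_px^2\le\frac43\kappa\,q_p$. Since
$\int_\Gamma n(\widehat n-1)\ge2q_p-2$, the required inequality follows from
Lemma~\ref{l-inner}.

Direct computation shows that $\epsilon_4,\ldots,\epsilon_{11}$ are
$$ 2,\quad -5,\quad 6,\quad -35,\quad -14,\quad -123,\quad -106,\quad -671\,. $$
For $p\ge12$, we use $q_p\ge2^{p-1}-2^{p/2}$ and $d_j\le3^{j-1}$, separating
the possible divisor $p/2$ from those with $j\le p/3$. This gives
$$ 2^{-p}\epsilon_p~\le~2^{-p}\Big(\frac p{12}\,3^{p/2}+\frac p2\,3^{p/3}
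 +\frac23\,2^{p/2}\Big)-\frac13\,. $$
The right side decreases for $p\ge12$, and at $p=12$ it is less than
$1258/4096-1/3<0$.\qed

\section{The Lower Bound}\label{s-low}

It remains to show that $xn$ cannot stay close to the integers throughout the
outer tree. Let
$$ h(x)~=~\begin{cases}1-x&\text{for }0<x\le\frac13\,,\\
 3-x-\frac2{3x}&\text{for }\frac13\le x\le\frac12\,,\end{cases}
\qquad\quad \eta_p~=\sum_{j|p,\;j<p}|\mu(p/j)|\,3^{j-p}\,. $$

\begin{lem}\label{l-outer}
If $0<x\le1/2$ and $xd$ is an integer, then
$$ \int_{T^+}\nr{xn}^2~\ge~u_p\,x\,\big(h(x)-\eta_p\big)\,. $$
\end{lem}

{\bf Proof.} Set $\mu(p/j)=0$ when $j$ does not divide $p$. By
Lemma~\ref{l-count}, every simple ball of level $k\le p$ contains the same
number
$$ n_k~=~\sum_{j=k}^p\mu(p/j)\,3^{j-k} $$
of roots of $\Psi_p$. Here $n_p=1$, $n_1=d$, and $n_k=3n_{k+1}+\mu(p/k)$. We
keep only the edges of simple balls. These have length $2$, and
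$u_k\ge3^{k-p}u_p$ by Lemma~\ref{l-simple}. Thus
\begin{equation}\label{e-sum}
 \int_{T^+}\nr{xn}^2~\ge~2u_p\sum_{k=2}^p3^{k-p}\,\nr{xn_k}^2\,.
\end{equation}
The function $\psi(s)=\frac12\nr s(1-\nr s)$ has Lipschitz constant $\frac12$,
and satisfies
$$ \nr s^2~=~\psi(s)-\tfrac13\,\psi(3s)+\max\big(0,\,\nr s-\tfrac13\big)\,, $$
as one checks separately on $[0,\frac13]$ and on $[\frac13,\frac12]$. Apply this
with $s=xn_k$, discarding the last term unless $k=p$, and note that
$$ \psi(3xn_k)~\le~\psi(xn_{k-1})+\tfrac x2\,\big|\mu\big(p/(k-1)\big)\big|\,. $$
The sum in (\ref{e-sum}) then telescopes. Since $\psi(xn_1)=\psi(xd)=0$, it is
at least
$$ \psi(x)+\max\big(0,\,x-\tfrac13\big)-\tfrac x2\,\eta_p
 ~=~\tfrac x2\,\big(h(x)-\eta_p\big)\,.\eqno\square $$
\smallskip

{\bf Proof of Theorem~\ref{t-main}.} By Lemma~\ref{l-upper}, only the lower
bound remains. Since $d_3<9$ we may assume that $p\ge4$, and we need only
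consider a function of degree $\gamma<d$. Let $x$ be as in
Theorem~\ref{t-tree}. The polynomial $z_p/\Psi_p$ has no zeros on $\cS_p$, so
(\ref{e-zeros}) gives $\int_Tn(\widehat n-n)=d\,(3^{p-1}-d)$. Using this and
(\ref{e-outer}), we can rewrite (\ref{e-tree}) as
$$ 2x\gamma~\ge~x^2d+\int_{T^+}\nr{xn}^2-\int_{T^-}\big(x^2n\,\widehat n-\nr{xn}^2\big)\,. $$
By Corollary~\ref{c-inner} and Lemma~\ref{l-outer}, it follows that
\begin{equation}\label{e-final}
 \gamma~\ge~\frac{u_p}2\,\big(h(x)-\eta_p\big)+\frac{xd}2
 -\frac{\kappa(x)}{2x}\Big(\frac d2+\epsilon_p\Big)\,.
\end{equation}

{\bf Case 1.} Suppose that $p=5$ or $p\ge7$, so that $\epsilon_p<0$. We first
check that
$$ \tfrac{82}{81}\,\big(1-\tfrac32\,\eta_p\big)~\ge~d/3^{p-1}\,. $$
If $p$ is a prime power, then the right side is $1-\eta_p$, and the inequality
holds since $\eta_p\le1/81$. Otherwise $p\ge10$, so that
$\eta_p\le\frac32\,3^{-p/2}\le1/162$ and the left side exceeds $1$.

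Since $h\ge2/3$, we have $h-\eta_p\ge(1-\frac32\eta_p)\,h$. By
Lemma~\ref{l-simple}, the first term on the right of (\ref{e-final}) is
therefore at least $d\,h(x)/9$. For $x\le1/3$ we conclude that
$$ \frac\gamma d~\ge~\frac{1-x}9+\frac x2-\frac{3x}8~=~\frac19+\frac x{72}\,, $$
and for $x\ge1/3$ that
$$ \frac\gamma d~\ge~\frac{7x}{18}+\frac{11}{216\,x}-\frac16
 ~\ge~\sqrt{\frac{77}{972}}-\frac16~>~\sqrt{\frac{75}{972}}-\frac16~=~\frac19\,. $$

{\bf Case 2.} For $p=4$ we have $d=24$, $u_4=7$ and $\eta_4=1/9$. According as
$x\le1/3$ or $x\ge1/3$, the right side of (\ref{e-final}) is
$$ \frac{28}9-2x\qquad\text{or}\qquad\frac{17x}2+\frac7{6x}-\frac{35}9\,. $$
Each exceeds $2.4$ on its interval. Since $\gamma$ is an integer,
$\gamma\ge3>24/9$.
\smallskip

{\bf Case 3.} For $p=6$ we have $d=232$, $u_6=57$ and $\eta_6=13/243$. The two
expressions are now
$$ \frac{2185}{81}-4x\qquad\text{and}\qquad\frac{175x}2+\frac{23}{2x}-\frac{3080}{81}\,. $$
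Each exceeds $25.4$ on its interval, so that $\gamma\ge26>232/9$.\qed

\section{The Canonical Parameter}\label{s-can}

The \df{canonical parameter} $t$ of \cite[\S2]{BKM} is a local primitive of the
nowhere vanishing holomorphic $1$-form
$$ dt~=~\frac{da}{\partial z_p/\partial v}~=~\frac{d\alpha}{3\,z_p'} $$
on $\cS_p$. Bonifant, Kiwi and Milnor found by computation that this form has a
non-zero period when $p=3$, and conjectured the same for all $p\ge3$.

\begin{theo}\label{t-can}
For every $p\ge3$, the form $dt$ is not exact on $\cS_p$.
\end{theo}

We will use the following facts from \cite[\S\S5--7]{BKM} and \cite{BKM2}.

\begin{itemize}
\item[$\bullet$] The form $dt$ is meromorphic on $\ocS_p$, with poles only at
the ideal points of trivial kneading sequence. There is one such point for each
root $\beta$ of $G_p$ of exact period $p$. At this point $1/\alpha$ is a local
coordinate, and $\alpha c$ takes the value $\beta$.
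\item[$\bullet$] At any ideal point, if $\alpha$ has a pole of order $r\ge 1$,
then the form $\omega=z_1\cdots z_{p-1}\,dt$ has order $(p-2)\,r-1$. (This is
the formula for the winding number in the proof of \cite[Theorem~7.2]{BKM}.)
In particular, $\omega$ is holomorphic on $\ocS_p$ when $p\ge3$.
\end{itemize}

\noindent A single valued $t$ would be a function of degree $q_p<2^{p-1}$, which
Theorem~\ref{t-main} excludes for large $p$. A residue computation covers all
periods at once.\medskip

{\bf Proof of Theorem~\ref{t-can}.} The roots $\beta$ of $G_p$ are algebraic
integers, and
$$ G_p'(\beta)~=~1+2\,G_{p-1}(\beta)\,G_{p-1}'(\beta)~\equiv~1\pmod 2\,. $$
In particular they are simple. Suppose that $t$ is single valued. Then it is
meromorphic on $\ocS_p$, with poles only at the ideal points of trivial
kneading sequence. At the point corresponding to $\beta$, Equation
(\ref{e-quad}) gives
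$$ z_j~\sim~\frac{G_j(\beta)}\alpha\quad(0<j<p)\,,\qquad
 dt~\sim~\frac{d\alpha}{3\,G_p'(\beta)}\,,\qquad
 t~\sim~\frac{\alpha}{3\,G_p'(\beta)}\,. $$
Put $\Pi=G_1\cdots G_{p-1}$. The residue theorem, applied to $t^{p-2}\omega$,
shows that
$$ \sum_{G_p(\beta)=0}\frac{\Pi(\beta)}{G_p'(\beta)^{p-1}}~=~0\,. $$
Here the roots of smaller period may be included, since $\Pi$ vanishes at them.
On the other hand $\Pi$ is monic of degree $\deg G_p-1$, so that Lagrange
interpolation gives
$$ \sum_{G_p(\beta)=0}\frac{\Pi(\beta)}{G_p'(\beta)}~=~1\,. $$
These two sums are congruent modulo any prime above $2$ in the splitting field
of $G_p$. This contradiction completes the proof.\qed

\end{document}
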